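\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage[top=1.5in,bottom=1.2in,left=1.2in,right=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{ThrmAOne}{Theorem A1}
\newtheorem*{ThrmATwo}{Theorem A2}
\newtheorem*{ThrmB}{Theorem B}
\newtheorem*{ThrmC}{Theorem C}
\newtheorem*{ThrmD}{Theorem D}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\bbh{\mathbb{H}}
\def\bbr{\mathbb{R}}
\def\bbq{\mathbb{Q}}
\def\bbc{\mathbb{C}}
\def\PGL{\mathrm{PGL}}
\def\SL{\mathrm{SL}}
\def\tif{\tilde{f}}
\def\Lap{\mathsf{L}}
\def\dd{\,\mathrm{d}}
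\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Modular embeddings and thin monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that modular embeddings are the only source of thin monodromy on Hilbert modular surfaces and on all other irreducible finite-volume quotients of the bidisc. If an algebraic curve maps non-constantly to such a surface, then either the image of its fundamental group has finite index or the map factors through a modular embedding. This is deduced from a criterion for a discrete subgroup of $\PGL_2(\bbr)^+\times\PGL_2(\bbr)^+$ to be a lattice, whose proof needs neither unipotent elements nor positivity of the curve. It follows that a map is covered by a modular embedding precisely when it is injective on fundamental groups, and that arithmeticity of the monodromy is preserved by field automorphisms of $\bbc$. Finally we show that triangle groups of arithmetic dimension two without a discrete conjugate are lattices.
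\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\noindent
Let $\bbh$ be the upper half plane and $G=\PGL_2(\bbr)^+$ its automorphism group. Let $\varGamma\subset G\times G$ be a torsion-free irreducible lattice and $S=\varGamma\backslash\bbh^2$. Thus $S$ is, up to finite coverings, a Hilbert modular surface or a compact quaternionic Shimura surface. A non-constant morphism $f\colon C\to S$ from a smooth connected complex algebraic curve has a \emph{monodromy group} $f_\ast\pi_1(C)\subseteq\varGamma$. The subject of this article is the question when this group has finite index in $\varGamma$. For Hilbert modular surfaces it is the question whether the monodromy of a family of abelian surfaces with real multiplication is arithmetic. It belongs to a general problem that goes back to Griffiths and Schmid \cite{GS} and is surveyed in \cite{Sarnak}; Zariski dense subgroups of infinite index are now called \emph{thin}.

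Lift $f$ to a holomorphic map $\tif=(\tif_1,\tif_2)\colon\bbh\to\bbh^2$ between the universal covers.

\begin{Definition}
The morphism $f$ is \emph{covered by a modular embedding} if $\tif_1$ or $\tif_2$ is a biholomorphism. It \emph{factors through a modular embedding} if $f=f'\circ p$, where $p\colon C\to C'$ is a morphism of smooth curves and $f'\colon C'\to S$ is covered by a modular embedding.
\end{Definition}

Modular embeddings were introduced in \cite{CW,SSW}, and we use the formulation of Kucharczyk \cite{K}. Their images are also called Kobayashi geodesics \cite{MV}. Previous results on our question are of three kinds.
\begin{enumerate}
\item If $f$ factors through a modular embedding, then its monodromy group is discrete in one factor of $G\times G$, so it has infinite index. Apart from Shimura curves, this applies to the curves attached to Fuchsian triangle groups \cite{CW} and to Teichm\"uller curves \cite{McM,Moe}, which give thin groups.
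\item The weak Lefschetz theorems of Nori \cite{Nori} and of Napier and Ramachandran \cite{NR} give finite index for compact curves that are sufficiently positive, for instance for immersed curves with ample normal bundle. See \cite{CS} for an application to unions of geodesic curves on Shimura surfaces.
\item On a Hilbert modular surface one can try to find a horospherical lattice in the monodromy group and apply \cite{Vas} or \cite{BM}, or one can compute with a presentation of $\varGamma$. This has to be done family by family; for the Wiman--Edge pencil see \cite{FL,Stover}. If $S$ is compact there are no unipotent elements to start from.
\end{enumerate}
We show that (i) is the only obstruction to finite index.

\subsubsection*{Monodromy of curves}
Our main result holds for affine and projective curves alike.

\begin{ThrmAOne}
Let $f\colon C\to S$ be a non-constant morphism from a smooth connected curve. Then exactly one of the following holds:
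\begin{enumerate}
\item $f_\ast\pi_1(C)$ has finite index in $\varGamma$.
\item $f$ factors through a modular embedding.
\end{enumerate}
\end{ThrmAOne}

In \cite[Theorems A1 and A2]{K} modular embeddings are recognised by the degree of a line bundle. We obtain a criterion that involves nothing but fundamental groups.

\begin{ThrmATwo}
A non-constant morphism $f\colon C\to S$ is covered by a modular embedding if and only if $f_\ast\colon\pi_1(C)\to\varGamma$ is injective.
\end{ThrmATwo}

These are Theorem~\ref{Thm:Dichotomy} and Corollary~\ref{Cor:Injective} below. They reduce the question of thinness to the computation of two degrees (Corollary~\ref{Cor:Numerical}). Together with \cite[Theorem~B]{K} they also show that finiteness of the index is invariant under $\Aut\bbc$ (Corollary~\ref{Cor:Galois}). This does not follow from the invariance of the \'etale fundamental group, since a thin subgroup can be dense in the profinite topology.

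The groups that do have infinite index turn out to be as large as possible.

\begin{ThrmB}
Let $M\subseteq\varGamma$ be the monodromy group of a non-constant morphism $C\to S$.
\begin{enumerate}
\item A group $\varLambda$ with $M\subseteq\varLambda\subseteq\varGamma$ has finite index in $\varGamma$ or contains $M$ with finite index.
\item Let $M^\ast$ be the monodromy group of a second such morphism, whose image has a different Zariski closure. Then $M$ and $M^\ast$ generate a subgroup of finite index in $\varGamma$.
\end{enumerate}
\end{ThrmB}

This is Theorem~\ref{Thm:Maximal} below. For example, up to commensurability there is no group strictly between the Veech group of a primitive Teichm\"uller curve in genus two and its Hilbert modular group.

\subsubsection*{Discrete subgroups}
Benoist asked whether a free group or a surface group can be a discrete subgroup of $G\times G$ with dense projections to both factors. Brody, Fisher, Mj and van Limbeek ask more generally whether all discrete irreducible subgroups of such products are lattices; see \cite[Section~3.1]{BFML} for both questions. The results above come from a positive answer for groups with algebraic entries whose quotient of the bidisc receives a curve. We say that a subgroup of $G$ has \emph{algebraic entries} if its adjoint action is given by matrices with algebraic entries in some basis of the Lie algebra.

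\begin{ThrmC}
Let $\varLambda\subset G\times G$ be a discrete subgroup whose two projections are dense, the second having algebraic entries. Assume that there are a torsion-free lattice $\varPi\subset G$, a homomorphism $\varPi\to\varLambda$ and an equivariant holomorphic map $\bbh\to\bbh^2$ with both components non-constant. Then $\varLambda$ is a lattice.
\end{ThrmC}

This is Theorem~\ref{Thm:Criterion} below. Here is the idea of the proof. If $\varLambda$ has infinite covolume, there are bounded $\varLambda$-invariant functions $\varPhi(z_1,z_2)$ whose Laplacian in $z_1$ is nearly $1$ on large sets. Holomorphic maps preserve Brownian paths, so the curve provides one random walk on $\varLambda$ that behaves like Brownian motion in each of the two factors. This turns the equation in $z_1$ into a difference equation in $z_2$. One solution of the latter is essentially the distance from a base point, and a spectral gap argument shows that at infinity $\varPhi$ must look like a multiple of this solution. But the distance function is changed drastically by elements of $\varLambda$ that hardly move $z_1$, whereas $\varPhi$ is not.

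Two tools are borrowed. The random walk is a variant of the discretisation of Furstenberg \cite{Fur} and Lyons and Sullivan \cite{LS}, made symmetric as in \cite{BL} and built with the splitting device of \cite{Num}. The spectral input is the local spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}.

\subsubsection*{Triangle groups}
Consider a compact hyperbolic triangle whose angles are rational multiples of $\pi$. Let $\varDelta\subset G$ be the group generated by the rotations about its vertices through twice the angles; it is a projective monodromy group of Gauss's hypergeometric equation. It is usually not discrete, and the discrete cases were listed by Knapp \cite{Knapp}. Its \emph{arithmetic dimension} is the number of real places at which its invariant quaternion algebra splits.

\begin{ThrmD}
If $\varDelta$ has arithmetic dimension two, then either it is discrete at one of the two split places, or these places embed it as an irreducible lattice in $G\times G$.
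\end{ThrmD}

This is Theorem~\ref{Thm:Triangle} below. For instance, the triangle with angles $\frac\pi5,\frac{2\pi}5,\frac\pi7$ produces a cocompact irreducible lattice generated by two elements of order five (Example~\ref{Ex:557}).

\subsubsection*{Outline}
Section~2 collects elementary facts on equivariant holomorphic maps and treats groups with a discrete projection. In Section~3 we construct the random walk, and in Section~4 we prove a Poincar\'e inequality and an energy inequality for it. These are combined in Section~5 to prove Theorem~C. The other theorems are deduced in Section~6.

\subsubsection*{Notation}
The components of $\gamma\in G\times G$ are $\gamma_1,\gamma_2$, and the projections of a subgroup $\varLambda$ are $\varLambda_1,\varLambda_2$. On $\bbh$ we write $d$ for the distance in curvature $-1$, $\mathrm{d}A$ for the area and $\Lap$ for the Laplacian, with $\Lap\le0$. We put
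\[
D(z,z')=2\log\cosh\tfrac12d(z,z').
\]
As a function of either variable it satisfies $\Lap D=1$ and $\lvert\nabla D\rvert\le1$, and $d-\log4\le D\le d$. A function on $\bbh$ has \emph{linear growth} if it is $O(1+d(z_0,\cdot))$ for some point $z_0$. A smooth function $v$ is \emph{tame} if $v$ and $\Lap v$ have linear growth. All functions in Sections 3 to 5 are real-valued. The integral of $v$ against a measure $\nu$ is often written $\nu(v)$, and $\osc_Uv=\sup_Uv-\inf_Uv$. We write $X\ll Y$ if $X$ is at most a constant times $Y$. The constant may depend on the group, the curve and the choices made in Section~3; further dependence is shown by subscripts.

\section{Curves in quotients of the bidisc}

\noindent
The material of this section is standard or close to it. We give proofs in the form needed later.

\subsection{Equivariant holomorphic maps}

\begin{Definition}
Let $\varLambda\subset G\times G$ be a subgroup. A \emph{curve for $\varLambda$} is a triple $(\varPi,\varphi,\tif)$ consisting of a torsion-free lattice $\varPi\subset G$, a homomorphism $\varphi\colon\varPi\to\varLambda$ and a $\varphi$-equivariant holomorphic map $\tif\colon\bbh\to\bbh^2$ whose components are both non-constant.
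\end{Definition}

By the Schwarz--Pick lemma $\tif_j$ does not increase distances. Hence $J_j=\lVert\mathrm{d}\tif_j\rVert^2$ is at most $1$, and by conformality
\begin{equation}\label{Eq:Conformal}
\Lap(v\circ\tif_j)=J_j\cdot(\Lap v)\circ\tif_j .
\end{equation}

\begin{Lemma}\label{Lem:Stokes}
On a hyperbolic Riemann surface of finite area, a bounded smooth one-form $\alpha$ with $\mathrm{d}\alpha\ge0$ is closed.
\end{Lemma}
\begin{proof}
Truncate the cusps along horocycles, apply Stokes's theorem, and let the lengths of the horocycles tend to zero.
\end{proof}

\begin{Lemma}\label{Lem:DiscreteOrDense}
Let $\varPi\subset G$ be a torsion-free lattice, $\varTheta\subseteq G$ a subgroup and $u\colon\bbh\to\bbh$ a non-constant holomorphic map, equivariant for a homomorphism $\varPi\to\varTheta$.
\begin{enumerate}
\item $\varTheta$ has no finite orbit in $\bbh\cup\partial\bbh$, and it is either discrete or dense in $G$.
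\item If $\varTheta$ is discrete and torsion-free, then it is a lattice and $u$ induces a non-constant morphism of algebraic curves $\varPi\backslash\bbh\to\varTheta\backslash\bbh$.
\end{enumerate}
\end{Lemma}
\begin{proof}
If there is a finite orbit, we may shrink $\varPi$ so that its image fixes a point $z_0\in\bbh$ or the point $\infty$. The area form then has an invariant bounded primitive, namely $\ast\mathrm{d}D(z_0,\cdot)$ or $y^{-1}\mathrm{d}x$. Its pullback by $u$ contradicts Lemma~\ref{Lem:Stokes}. A group without finite orbits acts irreducibly on the Lie algebra of $G$, so its closure has dimension zero or three.

For (ii) we use the Picard theorem for Riemann surfaces \cite{Roy}: a holomorphic map from a punctured disc to a hyperbolic Riemann surface $W$ extends over the puncture, as a map to $W$ or to $W$ with one puncture filled in. So the compactification of $\varPi\backslash\bbh$ maps non-constantly to $\varTheta\backslash\bbh$ with finitely many punctures filled in. The latter surface is therefore compact.
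\end{proof}

\subsection{Irreducible lattices}\label{Subs:Lattices}

Let $\varGamma\subset G\times G$ be a torsion-free irreducible lattice. By Margulis's arithmeticity theorem \cite[Chapter~IX]{Mar} it lies in $B^\times/F^\times$ for a quaternion algebra $B$ over a totally real field $F$ that splits at exactly two real places. In particular both projections are injective on $\varGamma$ and have algebraic entries. Every subgroup of finite index has dense projections, and it has finite abelianisation by the normal subgroup theorem \cite[Chapter~IV]{Mar}. The quotient $S=\varGamma\backslash\bbh^2$ is a quasi-projective surface, and holomorphic maps from smooth algebraic curves to $S$ are algebraic \cite[Theorem~3.10]{Borel}.

\begin{Lemma}\label{Lem:MorphismGivesCurve}
Let $f\colon C\to S$ be a non-constant morphism from a smooth connected curve. Then $C=\varPi\backslash\bbh$ for a torsion-free lattice $\varPi$, and $(\varPi,f_\ast,\tif)$ is a curve for $\varGamma$.
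\end{Lemma}
\begin{proof}
The curve $C$ is hyperbolic by Liouville's theorem. Suppose that, say, $\tif_2$ is constant. Then the second projection of $f_\ast\varPi$ fixes a point and is abelian. By injectivity the first projection is abelian too, so it has a finite orbit in $\bbh\cup\partial\bbh$. This contradicts Lemma~\ref{Lem:DiscreteOrDense} applied to $\tif_1$.
\end{proof}

\subsection{Groups with a discrete projection}

The following is a form of the familiar fact that an irreducible local system on a curve carries essentially at most one polarised variation of Hodge structure.

\begin{Proposition}\label{Prop:Graph}
Let $\varLambda\subset G\times G$ be a torsion-free subgroup that admits a curve. Assume that the first projection is injective on $\varLambda$ with discrete image. Then $\varLambda_1$ is a lattice, and there is a holomorphic map $\psi\colon\bbh\to\bbh$ with $\psi\circ\gamma_1=\gamma_2\circ\psi$ for all $\gamma\in\varLambda$, such that $\tif_2=\psi\circ\tif_1$ for every curve for $\varLambda$.
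\end{Proposition}
\begin{proof}
By Lemma~\ref{Lem:DiscreteOrDense}, $C'=\varLambda_1\backslash\bbh$ is an algebraic curve. The space $E=\varLambda\backslash\bbh^2$ is a flat disc bundle over $C'$. Two curves for $\varLambda$ give holomorphic maps $f\colon C\to E$ and $f^\ast\colon C^\ast\to E$ lying over non-constant morphisms $p\colon C\to C'$ and $p^\ast\colon C^\ast\to C'$. We claim that $p(c)=p^\ast(c^\ast)$ implies $f(c)=f^\ast(c^\ast)$.

Let $Z$ be the normalisation of an irreducible component of $C\times_{C'}C^\ast$. It is a hyperbolic algebraic curve dominating $C$ and $C^\ast$. The fibre coordinates of $f$ and $f^\ast$ are non-constant holomorphic maps $u,u^\ast$ from the universal cover of $Z$ to $\bbh$, equivariant for one and the same representation. So $D(u,u^\ast)$ is a function on $Z$, and its gradient is bounded by the Schwarz--Pick lemma. In the disc model
\begin{equation}\label{Eq:DiscModel}
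D(z,z')=\log\frac{\lvert1-z\bar z'\rvert^2}{(1-\lvert z\rvert^2)(1-\lvert z'\rvert^2)} .
\end{equation}
Its complex Hessian has diagonal entries $(1-\lvert z\rvert^2)^{-2}$ and $(1-\lvert z'\rvert^2)^{-2}$ and off-diagonal entries of modulus $\lvert1-z\bar z'\rvert^{-2}$. Thus $D$ is plurisubharmonic, and strictly so where $z\ne z'$. By Lemma~\ref{Lem:Stokes} the subharmonic function $D(u,u^\ast)$ is harmonic. As $u$ is non-constant this forces $u=u^\ast$, which proves the claim.

Taking $f^\ast=f$, we get a section $s$ of $E$ over the cofinite set $p(C)$ with $f=s\circ p$. It is holomorphic outside a finite set. In a local flat trivialisation it is a bounded function, so it extends holomorphically to $C'$; the extension has values in the open disc by the maximum principle. By the claim and by continuity, $f^\ast=s\circ p^\ast$ for every curve for $\varLambda$. The lift of $s$ has the form $z\mapsto(z,\psi(z))$.
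\end{proof}

\section{The random walk attached to a curve}

\noindent
Fix a countable subgroup $\varLambda\subset G\times G$ and a curve $(\varPi,\varphi,\tif)$ for it. The next proposition contains all the information about the curve that enters the proof of Theorem~C. The essential point is that the same measure $\mu$ serves both factors.

\begin{Proposition}\label{Prop:Walk}
There exist a symmetric probability measure $\mu$ on $\varLambda$, a point $o\in\bbh$, a number $0<\eta\le1$ and, for $j=1,2$, a probability measure $\kappa_j$ on $\bbh$ with smooth compactly supported density and a positive measure $\nu_j$ on $\bbh$ of finite mass $c_j>0$, with the following properties.
\begin{enumerate}
\item $\kappa_2$ is invariant under the rotations about $o$.
\item Writing $\lvert\gamma\rvert=d(o,\gamma_2o)$ and $r(z)=d(o,z)$, we have
\[
\sum_\gamma\mu(\gamma)\mathrm{e}^{4\eta\lvert\gamma\rvert}<\infty
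\qquad\text{and}\qquad\nu_2(\mathrm{e}^{\eta r})<\infty .
\]
\item For $j=1,2$ and every tame function $v$,
\[
\sum_\gamma\mu(\gamma)\kappa_j(v\circ\gamma_j)-\kappa_j(v)=\nu_j(\Lap v).
\]
\item There is an open disc $U_0\subset\bbh$ such that every bounded smooth function $v$ with $\lvert\Lap v\rvert\le1$ satisfies
\[
\osc_{U_0}v\ll1+\sum_\gamma\mu(\gamma)\lvert\kappa_1(v\circ\gamma_1)-\kappa_1(v)\rvert .
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
We write $\tilde C$ for the source of $\tif$ and put $C=\varPi\backslash\tilde C$. Choose $p_0\in\tilde C$ where $\mathrm{d}\tif_1$ and $\mathrm{d}\tif_2$ do not vanish, and let $o=\tif_2(p_0)$. Choose a small open neighbourhood $\mathcal{B}$ of $p_0$ such that the $\varPi$-translates of its closure are disjoint, both $\tif_j$ are injective near its closure, and $\tif_2(\mathcal{B})$ is a disc centred at $o$. Let $\chi_1$ be a smooth function on $\tilde C$ of integral one, positive on $\mathcal{B}$ and zero elsewhere, such that the image of $\chi_1\mathrm{d}A$ under $\tif_2$ is rotation invariant. Let $\kappa_j$ be the image of $\chi_1\mathrm{d}A$ under $\tif_j$; this gives (i). For $\delta\in\varPi$ put $\chi_\delta=\chi_1\circ\delta^{-1}$, and let $\chi=\sum_\delta\chi_\delta$ and $X=\bigcup_\delta\delta\mathcal{B}$.

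\smallskip\noindent\emph{Step 1: a Green kernel.}
Let $k_t(p,q)$ be the heat kernel of $\Lap-\chi$ on $\tilde C$. It is positive, symmetric, $\varPi$-invariant and bounded by the heat kernel $k^0_t$ of $\Lap$. On $L^2(C)$ the eigenvalue $0$ of $\Lap$ is simple and isolated, so $-\Lap+\chi\ge\lambda$ for some $\lambda>0$. The constant function lies in $L^2(C)$, and the heat kernel of $C$ at time one has bounded $L^2$-norm when one variable stays in a compact set. Therefore
\[
\int k_t(p,q)\dd A(q)\ll\mathrm{e}^{-\lambda t}\qquad(p\in X).
\]
For $0<a\le\frac12$ we have $\Lap\mathrm{e}^{2aD}\le4a\mathrm{e}^{2aD}$, whence $\int k^0_t(p,q)\mathrm{e}^{2ad(p,q)}\dd A(q)\le4\mathrm{e}^{4at}$. Fix such an $a$ with $a<\lambda/4$. By the Cauchy--Schwarz inequality $\int k_t(p,q)\mathrm{e}^{ad(p,q)}\dd A(q)$ decays exponentially in $t$, uniformly for $p\in X$. So the kernel $\mathsf{K}=\int_0^\infty k_t\dd t$ satisfies
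\begin{equation}\label{Eq:KMoment}
\sup_{p\in X}\int\mathsf{K}(p,q)\mathrm{e}^{ad(p,q)}\dd A(q)<\infty .
\end{equation}
For a tame function $u$ the formulae of It\^o and Feynman--Kac give
\[
\mathrm{e}^{t(\Lap-\chi)}u-u=\int_0^t\mathrm{e}^{s(\Lap-\chi)}(\Lap-\chi)u\dd s .
\]
Put $\mathsf{Q}u=\mathsf{K}(\chi u)$. Letting $t\to\infty$ we obtain
\begin{equation}\label{Eq:QIdentity}
\mathsf{Q}u=u+\mathsf{K}\Lap u\qquad\text{on }X.
\end{equation}
In particular $\mathsf{Q}1=1$. So $\mathsf{Q}$ is a Markov kernel on $X$, and it is symmetric with respect to $\chi\,\mathrm{d}A$.

\smallskip\noindent\emph{Step 2: splitting.}
Write $u_\delta=\int u\chi_\delta\dd A$, and let $\mathsf{N}u$ be the function on $X$ that equals $u_\delta$ on $\delta\mathcal{B}$. Choose $0<\theta<1$ with $\mathsf{K}\ge\theta$ on $\mathcal{B}\times\mathcal{B}$. Then $\mathsf{R}=\mathsf{Q}-\theta\mathsf{N}$ is a non-negative $\varPi$-invariant kernel of mass $1-\theta$, again symmetric with respect to $\chi\,\mathrm{d}A$. For $0<b\le a$ and $x\ge0$ convexity gives $\mathrm{e}^{bx}\le1+\frac ba\mathrm{e}^{ax}$. By (\ref{Eq:KMoment}) we can therefore fix $b$ so small that $\int\mathrm{e}^{bd(p,q)}\mathsf{R}(p,\mathrm{d}q)\le1-\theta/2$ for all $p\in X$. Then $\mathsf{V}=\sum_{k\ge0}\mathsf{R}^k$ has mass $1/\theta$, and
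\begin{equation}\label{Eq:VMoment}
\sup_{p\in X}\int\mathrm{e}^{bd(p,q)}\mathsf{V}(p,\mathrm{d}q)<\infty .
\end{equation}
Equation (\ref{Eq:QIdentity}) reads $\theta\mathsf{N}u=(1-\mathsf{R})u+\mathsf{K}\Lap u$. Applying $\mathsf{V}$ we find
\begin{equation}\label{Eq:Regeneration}
\sum_{\delta\in\varPi}\theta\,\mathsf{V}1_{\delta\mathcal{B}}(p)\,u_\delta=u(p)+\mathsf{V}\mathsf{K}\Lap u(p)\qquad(p\in X).
\end{equation}

\smallskip\noindent\emph{Step 3: the measures.}
Define a probability measure $\mu_0$ on $\varPi$ and a measure $\nu_0$ on $\tilde C$ by
\[
\mu_0(\delta)=\theta\int\chi_1\cdot\mathsf{V}1_{\delta\mathcal{B}}\dd A,\qquad
\nu_0(u)=\int\chi_1\cdot\mathsf{V}\mathsf{K}u\dd A .
\]
The symmetry and invariance of $\mathsf{V}$ show that $\mu_0(\delta)=\mu_0(\delta^{-1})$. The measure $\nu_0$ has positive density. By (\ref{Eq:KMoment}) and (\ref{Eq:VMoment}) both measures have a finite exponential moment of order $b$ for the distance from $p_0$. Let $\mu=\varphi_\ast\mu_0$, let $\nu_j$ be the image of $J_j\nu_0$ under $\tif_j$, and let $\eta=b/4$. Then (ii) holds because $\tif_2$ does not increase distances.

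If $v$ is tame then so is $u=v\circ\tif_j$, by (\ref{Eq:Conformal}), and $u_\delta=\kappa_j(v\circ\varphi(\delta)_j)$. Integrating (\ref{Eq:Regeneration}) against $\chi_1\mathrm{d}A$ gives (iii). For (iv) take $j=1$, subtract $u_1$ from both sides of (\ref{Eq:Regeneration}), take absolute values and integrate. This gives
\[
\kappa_1\bigl(\lvert v-\kappa_1(v)\rvert\bigr)\le\sum_\gamma\mu(\gamma)\lvert\kappa_1(v\circ\gamma_1)-\kappa_1(v)\rvert+c_1 .
\]
Choose concentric discs $U_0\Subset U_1\Subset\tif_1(\mathcal{B})$. The density of $\kappa_1$ is bounded below on $U_1$. So (iv) follows from the interior estimate $\sup_{U_0}\lvert v'\rvert\ll\lVert v'\rVert_{L^1(U_1)}+\sup_{U_1}\lvert\Lap v'\rvert$, applied to $v'=v-\kappa_1(v)$.
\end{proof}

\section{Two inequalities on the second factor}

\noindent
We keep the data of Proposition~\ref{Prop:Walk}. In this section $\varLambda$ acts on $\bbh$ through its second projection. For a function $h$ on $\bbh$ we write
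\[
(\gamma h)(z)=h(\gamma_2^{-1}z),\qquad Ph=\sum_\gamma\mu(\gamma)\,\gamma h .
\]
Since $\mu$ is symmetric, Proposition~\ref{Prop:Walk}(iii) says that
\begin{equation}\label{Eq:Balayage}
\kappa_2(Pv-v)=\nu_2(\Lap v)\qquad\text{for tame }v.
\end{equation}

\subsection{The Green measure and radial means}

Let $\mathcal{G}(z,z')=-\frac1{2\pi}\log\tanh\frac12d(z,z')$ be the Green function of $\bbh$, and let $m$ be the measure with density $\int\mathcal{G}(\cdot,z')\dd\kappa_2(z')$. This density is continuous, positive, radial and superharmonic. It equals $\mathcal{G}(\cdot,o)$ outside a disc, so it is comparable to $\mathrm{e}^{-r}$. Let $(r,\xi)$ be polar coordinates about $o$, with $\mathrm{d}\xi$ of mass one. Then
\begin{equation}\label{Eq:Polar}
\mathrm{d}m=\rho(r)\dd r\dd\xi,\qquad\rho(r)\to1\quad(r\to\infty).
\end{equation}
Let $A_th(z)$ be the mean of $h$ over the circle of radius $t$ about $z$. The operator $A_t$ is symmetric for $\mathrm{d}A$, acts on measures by duality, and commutes with $G$ and $\Lap$. Superharmonicity gives $A_tm\le m$. From now on $D$ with one argument means $D(o,\cdot)$.

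\begin{Lemma}\label{Lem:Green}
We have $\nu_2\le m$, and $m(Ph)\le m(h)$ for all measurable $h\ge0$. Moreover $PD-D=c_2$.
\end{Lemma}
\begin{proof}
For $h\in C_c^\infty(\bbh)$ the Green potential $v$ of $h$ is bounded and $\Lap v=-h$. So (\ref{Eq:Balayage}) becomes $m(Ph)+\nu_2(h)=m(h)$. This is an identity of Radon measures and implies the first two assertions.

Now fix $z$ and take $v=D(\cdot,z)$. The function $v\circ\gamma_2-D$ is harmonic and $\kappa_2$ is radial, so $\kappa_2(v\circ\gamma_2)=D(\gamma_2o,z)+\kappa_2(D)$. As $D(\gamma_2o,z)=(\gamma D)(z)$ and $\Lap v=1$, Proposition~\ref{Prop:Walk}(iii) gives $PD(z)-D(z)=c_2$.
\end{proof}

For a continuous function $h$ of linear growth we define its \emph{radial mean} $\varPsi_h$ and its \emph{non-radial part} $h^\flat$ by
\[
\varPsi_h(t)=c_2^{-1}\nu_2(A_th),\qquad h^\flat=h-\varPsi_h\circ r .
\]
Averaging over circles whose centres are distributed according to $\nu_2$ has the advantage that the result can be computed exactly from $Ph-h$.

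\begin{Lemma}\label{Lem:Radial}
If $h$ is smooth and has linear growth, then
\[
\varPsi_h(t)-\varPsi_h(0)=\frac1{c_2}\int_0^t\frac1{\sinh s}\int_0^s\kappa_2\bigl(A_x(Ph-h)\bigr)\sinh x\dd x\dd s .
\]
In particular $\varPsi_h$ is Lipschitz with constant $c_2^{-1}\sup\lvert Ph-h\rvert$, and $D^\flat$ is constant.
\end{Lemma}
\begin{proof}
Let $v=\int_0^t(\sinh s)^{-1}\int_0^s(A_xh)\sinh x\dd x\dd s$. By the divergence theorem $\Lap v=A_th-h$. So $v$ is tame, and the formula is (\ref{Eq:Balayage}). The other assertions follow from $(\sinh s)^{-1}\int_0^s\sinh x\dd x=\tanh\frac s2\le1$, from $\int_0^t\tanh\frac s2\dd s=2\log\cosh\frac t2$, and from Lemma~\ref{Lem:Green}.
\end{proof}

For $0<\eps\le1$ and $t\ge0$ put
\[
w_{\eps,t}=\mathrm{e}^{-\eps\lvert r-t\rvert},\qquad\lVert h\rVert_{\eps,t}^2=\int h^2w_{\eps,t}\dd m .
\]
We shall use the following obvious bounds, which are uniform in $\eps$ and $t$:
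\begin{equation}\label{Eq:Norms}
\lVert1\rVert_{\eps,t}\ll\eps^{-1/2},\qquad\lVert r-t\rVert_{\eps,t}\ll\eps^{-3/2},\qquad\lVert\gamma h\rVert_{\eps,t}\ll_\gamma\lVert h\rVert_{\eps,t}.
\end{equation}

\subsection{A Poincar\'e inequality}

We need the following result of Boutonnet, Ioana and Salehi Golsefidy, which we state for our group $G$.

\begin{Theorem}[{\cite[Theorem~A]{BISG}}]\label{Thm:BISG}
Let $\varTheta\subset G$ be a dense subgroup with algebraic entries, and let $\varOmega\subset G$ be a measurable set with compact closure and non-empty interior. There are a finite set $\varSigma\subset\varTheta$ and a constant $c>0$ such that every $u\in L^2(G)$ with integral zero over $\varOmega$ satisfies
\[
\lVert u\rVert_{L^2(\varOmega)}\le c\sum_{\sigma\in\varSigma}\lVert u(\sigma^{-1}\,\cdot\,)-u\rVert_{L^2(\varOmega)} .
\]
\end{Theorem}

Applied along the orbit maps of distant points, it controls a function on arbitrarily large annuli with one and the same constant.

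\begin{Proposition}\label{Prop:Poincare}
Assume that $\varLambda_2$ is dense and has algebraic entries. There is a finite set $\varSigma\subset\varLambda$ such that, for all $0<\eps\le\eta/4$, all $t\ge0$ and all continuous $h$ of linear growth,
\[
\lVert h^\flat\rVert_{\eps,t}\ll\sum_{\gamma\in\varSigma}\lVert\gamma h-h\rVert_{\eps,t}.
\]
\end{Proposition}
\begin{proof}
Let $\varOmega=\{g\in G\mid r(go)<1\}$, and let $\varSigma\subset\varLambda$ be a finite set whose second projection is as in Theorem~\ref{Thm:BISG}. For $s\ge0$ choose $z_s$ with $r(z_s)=s$. Let $\lambda_s$ be the image of the normalised Haar measure of $\varOmega$ under $g\mapsto gz_s$. As $\varOmega$ is right invariant under the stabiliser of $o$, the measure $\lambda_s$ is $A_s$ applied to the normalised area measure of the disc $\{r<1\}$. It is supported in $\{\lvert r-s\rvert\le1\}$, and $A_sm\le m$ shows that $\lambda_s\ll m$ in the sense of our notation, that is, $\lambda_s$ is at most a constant times $m$.

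Conversely, let $\lvert r(z)-s\rvert\le\frac12$. The circle of radius $s$ about $z$ passes within distance $\frac12$ of $o$. So it has an arc of length one in the disc $\{r<1\}$, or lies in it entirely. Hence the density of $\lambda_s$ at $z$ is $\gg\mathrm{e}^{-s}$, and $m$ is at most a constant times $\lambda_s$ on $\{\lvert r-s\rvert\le\frac12\}$.

For integers $k\ge0$ put
\[
Z_k=\{\lvert r-\tfrac k2\rvert\le\tfrac12\},\qquad b_k=\lambda_{k/2}(h),\qquad
q_k^2=\sum_{\gamma\in\varSigma}\int_{\lvert r-k/2\rvert\le1}(\gamma h-h)^2\dd m .
\]
Apply Theorem~\ref{Thm:BISG} to $g\mapsto h(gz_{k/2})-b_k$, cut off outside a large compact set. We get $\lVert h-b_k\rVert_{L^2(Z_k,m)}\ll q_k$. Both $m(Z_k)$ and $m(Z_k\cap Z_{k+1})$ are bounded above and below, so $\lvert b_{k+1}-b_k\rvert\ll q_k+q_{k+1}$. Consequently
\begin{equation}\label{Eq:Chain}
\lVert h-b_k\rVert_{L^2(Z_l,m)}\ll\sum_{\min(k,l)\le i\le\max(k,l)}q_i .
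\end{equation}

Next we compare $b_k$ with $\varPsi_h(s)$ for $\lvert s-\frac k2\rvert\le\frac12$. We have $\varPsi_h(s)=\beta_s(h)$ for the probability measure $\beta_s=c_2^{-1}A_s\nu_2$. Lemma~\ref{Lem:Green} gives $\beta_s\le c_2^{-1}m$. The exponential moment of $\nu_2$ gives $\beta_s(Z_l)\ll\mathrm{e}^{-\eta\lvert l-k\rvert/2}$. By the Cauchy--Schwarz inequality and (\ref{Eq:Chain}),
\[
\lvert\varPsi_h(s)-b_k\rvert\ll\sum_l\mathrm{e}^{-\eta\lvert l-k\rvert/4}\lVert h-b_k\rVert_{L^2(Z_l,m)}\ll\sum_i\mathrm{e}^{-\eta\lvert i-k\rvert/4}q_i .
\]
It follows that
\[
\int_{Z_k}(h^\flat)^2\dd m\ll\sum_i\mathrm{e}^{-\eta\lvert i-k\rvert/4}q_i^2 .
\]
Multiply this by $\mathrm{e}^{-\eps\lvert k/2-t\rvert}\le\mathrm{e}^{\eta\lvert i-k\rvert/8}\mathrm{e}^{-\eps\lvert i/2-t\rvert}$ and sum over $k$.
\end{proof}

\subsection{An energy inequality}

For a continuous function $h$ of linear growth we define
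\[
e_h=\Bigl(\sum_\gamma\mu(\gamma)\mathrm{e}^{-\eta\lvert\gamma\rvert}(\gamma h-h)^2\Bigr)^{1/2}.
\]
This function has linear growth as well. The damping factor is there to absorb the long jumps caused by cusps of the curve. The next result is a discrete inequality of Caccioppoli type.

\begin{Proposition}\label{Prop:Energy}
There is $0<\eps_0\le\eta/4$ such that, for all $0<\eps\le\eps_0$, all $t\ge0$, all $a\in\bbr$ and all continuous $h$ of linear growth,
\[
\lVert e_h\rVert_{\eps,t}^2\ll\eps\lVert h-a\rVert_{\eps,t}^2+\lVert h-a\rVert_{\eps,t}\lVert Ph-h\rVert_{\eps,t}.
\]
\end{Proposition}
\begin{proof}
Put $u=h-a$ and $w=w_{\eps,t}$, where $\eps\le\eta$. Since $\lvert\gamma r-r\rvert\le\lvert\gamma\rvert$, we have
\begin{equation}\label{Eq:Weights}
\gamma w\ge\mathrm{e}^{-\eta\lvert\gamma\rvert}w,\qquad\lvert w-\gamma w\rvert\le\eps\lvert\gamma\rvert\mathrm{e}^{\eta\lvert\gamma\rvert}w .
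\end{equation}
By Proposition~\ref{Prop:Walk}(ii), all sums and integrals below converge absolutely. Lemma~\ref{Lem:Green} gives $m(P(wu^2))\le m(wu^2)$. Insert $(\gamma u)^2=u^2+2u(\gamma u-u)+(\gamma u-u)^2$ and rearrange to obtain
\begin{multline*}
\int\sum_\gamma\mu(\gamma)(\gamma w)(\gamma u-u)^2\dd m\\
\le\int\sum_\gamma\mu(\gamma)(w-\gamma w)\bigl(u^2+2u(\gamma u-u)\bigr)\dd m-2\int wu\,(Ph-h)\dd m .
\end{multline*}
By (\ref{Eq:Weights}) the left-hand side is at least $\lVert e_h\rVert_{\eps,t}^2$. Moreover
\[
\sum_\gamma\mu(\gamma)\lvert\gamma\rvert\mathrm{e}^{\eta\lvert\gamma\rvert}\lvert\gamma u-u\rvert
\le\Bigl(\sum_\gamma\mu(\gamma)\lvert\gamma\rvert^2\mathrm{e}^{3\eta\lvert\gamma\rvert}\Bigr)^{1/2}e_h\ll e_h .
\]
So the first term on the right is $\ll\eps\lVert u\rVert_{\eps,t}^2+\eps\lVert e_h\rVert_{\eps,t}^2$. For small $\eps$ the last summand can be moved to the left.
\end{proof}

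\section{A criterion for lattices}

\noindent
This section is devoted to the proof of Theorem~C.

\begin{Theorem}\label{Thm:Criterion}
Let $\varLambda\subset G\times G$ be a discrete subgroup that admits a curve. Assume that $\varLambda_1$ and $\varLambda_2$ are dense and that $\varLambda_2$ has algebraic entries. Then $\varLambda$ is a lattice.
\end{Theorem}

We assume that $\varLambda$ has infinite covolume and work towards a contradiction. We use the notation of Sections 3 and~4, and write $\Lap_1$ for the Laplacian in the first variable of $\bbh^2$. No implied constant will depend on the parameters $n$, $\eps$ or $t$.

\subsection{Approximate potentials}

The assumption on the covolume is used only in the following lemma.

\begin{Lemma}\label{Lem:Potentials}
There is a sequence of bounded smooth $\varLambda$-invariant functions $\varPhi_n$ on $\bbh^2$ such that $\lvert\Lap_1\varPhi_n\rvert\le1$ and $\Lap_1\varPhi_n\to1$ pointwise.
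\end{Lemma}
\begin{proof}
On $L^2(\varLambda\backslash\bbh^2)\subset L^2(\varLambda\backslash(G\times G))$ the self-adjoint contraction $\mathrm{e}^{s\Lap_1}$ is right convolution with a positive probability density on $G\times1$. By strict convexity a fixed vector is invariant under $G\times1$. It therefore comes from a function on $G$ that is invariant under the dense subgroup $\varLambda_2$. Such a function is constant, and so the vector is zero because the volume is infinite. By the spectral theorem $\mathrm{e}^{s\Lap_1}\to0$ strongly as $s\to\infty$.

Let $\vartheta_n\colon\bbh^2\to[0,1]$ be smooth, $\varLambda$-invariant, compactly supported modulo $\varLambda$, and equal to $1$ on the ball of radius $n$ about $(o,o)$. For fixed $n$ the functions $\mathrm{e}^{s\Lap_1}\vartheta_n$ with $s\ge1$ are equicontinuous. This holds in the second variable because $\vartheta_n$ is Lipschitz, and in the first because they arise from bounded functions by applying $\mathrm{e}^{\Lap_1}$. Hence they tend to zero locally uniformly. Choose $s_n$ such that $\mathrm{e}^{s_n\Lap_1}\vartheta_n\le1/n$ on the ball of radius $n$, and put
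\[
\varPhi_n=-\int_0^{s_n}\mathrm{e}^{s\Lap_1}\vartheta_n\dd s .
\]
Then $\Lap_1\varPhi_n=\vartheta_n-\mathrm{e}^{s_n\Lap_1}\vartheta_n$.
\end{proof}

We have no control over $\sup\lvert\varPhi_n\rvert$, and boundedness will only serve to ensure convergence. Define bounded smooth functions on the second factor by
\[
h_n(z)=\kappa_1\bigl(\varPhi_n(\cdot,z)\bigr).
\]
The invariance of $\varPhi_n$ gives
\begin{equation}\label{Eq:Transfer}
(\gamma h_n)(z)=\kappa_1\bigl(\varPhi_n(\gamma_1\,\cdot\,,z)\bigr).
\end{equation}
So $(Ph_n-h_n)(z)=\nu_1(\Lap_1\varPhi_n(\cdot,z))$ by Proposition~\ref{Prop:Walk}(iii). Therefore
\begin{equation}\label{Eq:Drift}
\lvert Ph_n-h_n\rvert\le c_1\qquad\text{and}\qquad Ph_n-h_n\to c_1\ \text{pointwise}.
\end{equation}
For a compact set $U\subset\bbh$ let $\omega_{n,U}(z)=\osc_U\varPhi_n(\cdot,z)$.

\begin{Lemma}\label{Lem:Oscillation}
For $0<\eps\le\eps_0$ and $t\ge0$ we have
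\[
\lVert\omega_{n,U}\rVert_{\eps,t}\ll_U\eps^{-1/2}+\lVert e_{h_n}\rVert_{\eps,t}
\qquad\text{and}\qquad
\lVert h_n^\flat\rVert_{\eps,t}\ll\eps^{-1/2}+\lVert e_{h_n}\rVert_{\eps,t}.
\]
\end{Lemma}
\begin{proof}
By Proposition~\ref{Prop:Walk}(iv), (\ref{Eq:Transfer}) and the Cauchy--Schwarz inequality,
\[
\osc_{U_0}\varPhi_n(\cdot,z)\ll1+e_{h_n}(z).
\]
By invariance, $\osc_{\gamma_1U_0}\varPhi_n(\cdot,z)\ll1+(\gamma e_{h_n})(z)$ for every $\gamma\in\varLambda$. Since $\varLambda_1$ is dense, a closed disc containing $U$ is covered by finitely many of the discs $\gamma_1U_0$. By connectedness $\omega_{n,U}$ is at most the sum of the corresponding oscillations. With (\ref{Eq:Norms}) this proves the first estimate.

If $U$ contains the support of $\kappa_1$ and its image under $\gamma_1$, then $\lvert\gamma h_n-h_n\rvert\le\omega_{n,U}$ by (\ref{Eq:Transfer}). So the second estimate follows from the first and Proposition~\ref{Prop:Poincare}.
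\end{proof}

\subsection{Uniform estimates}

We first show that the energy of $h_n$ is bounded on each annulus of unit width.

\begin{Proposition}\label{Prop:APriori}
For $0<\eps\le\eps_0$ we have $\lVert h_n^\flat\rVert_{\eps,0}\ll\eps^{-1/2}$ and $\lVert\omega_{n,U}\rVert_{\eps,0}\ll_U\eps^{-1/2}$.
\end{Proposition}
\begin{proof}
Let $t\ge0$, $a=\varPsi_{h_n}(t)$ and $E=\lVert e_{h_n}\rVert_{\eps,t}$, which is finite. By (\ref{Eq:Drift}) and Lemma~\ref{Lem:Radial}, $\varPsi_{h_n}$ is Lipschitz with constant $c_1/c_2$. Hence Lemma~\ref{Lem:Oscillation} and (\ref{Eq:Norms}) give
\[
\lVert h_n-a\rVert_{\eps,t}\ll\lVert h_n^\flat\rVert_{\eps,t}+\lVert r-t\rVert_{\eps,t}\ll E+\eps^{-3/2}.
\]
Also $\lVert Ph_n-h_n\rVert_{\eps,t}\ll\eps^{-1/2}$. So Proposition~\ref{Prop:Energy} yields
\[
E^2\ll\eps(E+\eps^{-3/2})^2+\eps^{-1/2}(E+\eps^{-3/2})\ll\eps E^2+\eps^{-2}.
\]
For one sufficiently small value of $\eps$, independent of $n$ and $t$, this gives $E\ll1$. Thus
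\[
\int_{\lvert r-t\rvert\le1}e_{h_n}^2\dd m\ll1\qquad\text{for all }n\text{ and }t.
\]
Summing over annuli we get $\lVert e_{h_n}\rVert_{\eps,0}\ll\eps^{-1/2}$ for every $\eps\le\eps_0$. Now apply Lemma~\ref{Lem:Oscillation} again.
\end{proof}

After subtracting the right multiple of $D$, even the total energy stays bounded. Put
\[
c=c_1/c_2>0,\qquad g_n=h_n-cD .
\]

\begin{Proposition}\label{Prop:FiniteEnergy}
For $0<\eps\le\eps_0$ we have $\limsup_{n\to\infty}\lVert e_{g_n}\rVert_{\eps,0}\ll1$.
\end{Proposition}
\begin{proof}
By (\ref{Eq:Drift}) and Lemma~\ref{Lem:Green}, the functions $Pg_n-g_n$ are uniformly bounded and tend to zero pointwise. So $\lVert Pg_n-g_n\rVert_{\eps,0}\to0$ for fixed $\eps$. Let $a_n=\varPsi_{g_n}(0)$. By Lemma~\ref{Lem:Radial} and dominated convergence, $\varPsi_{g_n}(t)-a_n$ is $O(t)$ uniformly in $n$ and tends to zero for each $t$. Hence $\lVert\varPsi_{g_n}\circ r-a_n\rVert_{\eps,0}\to0$.

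We have $g_n^\flat=h_n^\flat-cD^\flat$, and $D^\flat$ is constant. So Proposition~\ref{Prop:APriori} gives
\[
\limsup_{n\to\infty}\lVert g_n-a_n\rVert_{\eps,0}\ll\eps^{-1/2}.
\]
Insert this into Proposition~\ref{Prop:Energy}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Criterion}]
Since $PD-D=c_2\neq0$, there is $\delta\in\varLambda$ with $\mu(\delta)>0$ and $\delta_2o\ne o$. Let $u=\delta D-D$. In the disc model with $o=0$, formula (\ref{Eq:DiscModel}) gives
\[
u(z)=\log\frac{\lvert1-\bar z\cdot\delta_2o\rvert^2}{1-\lvert\delta_2o\rvert^2}.
\]
So $u$ extends continuously to the closed disc, and it is not constant on the boundary circle. For $\gamma\in\varLambda$ put
\[
I(\gamma)=\Bigl(\int_{\partial\bbh}\bigl(u(\gamma_2^{-1}\xi)-u(\xi)\bigr)^2\dd\xi\Bigr)^{1/2}.
\]
By (\ref{Eq:Polar}),
\begin{equation}\label{Eq:Limit}
\lim_{\eps\to0}\eps^{1/2}\lVert\gamma u-u\rVert_{\eps,0}=I(\gamma).
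\end{equation}

Let $\gamma\in\varLambda$ be such that $\gamma_1$ lies in a fixed compact neighbourhood of the identity. We estimate the two terms on the right of
\begin{equation}\label{Eq:Split}
c(\gamma u-u)=(\gamma-1)(\delta h_n-h_n)-(\gamma-1)(\delta g_n-g_n).
\end{equation}
The signed measure $\tau=(\delta_1)_\ast\kappa_1-\kappa_1$ has mass zero and a smooth compactly supported density. Choose a compact set $U$, independent of $\gamma$, containing the supports of $\tau$ and $(\gamma_1)_\ast\tau$. By the invariance of $\varPhi_n$, the value of the first term of (\ref{Eq:Split}) at $z$ is the integral of $\varPhi_n(\cdot,z)$ against $(\gamma_1)_\ast\tau-\tau$. Its absolute value is thus at most $\lVert(\gamma_1)_\ast\tau-\tau\rVert_1\,\omega_{n,U}(z)$, where $\lVert\cdot\rVert_1$ is the total variation. Proposition~\ref{Prop:APriori} gives
\[
\lVert(\gamma-1)(\delta h_n-h_n)\rVert_{\eps,0}\ll\eps^{-1/2}\lVert(\gamma_1)_\ast\tau-\tau\rVert_1,
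\]
with a constant that does not depend on $\gamma$. For the second term we use $\lvert\delta g_n-g_n\rvert\ll e_{g_n}$, which holds because $\mu(\delta)>0$. By (\ref{Eq:Norms}) and Proposition~\ref{Prop:FiniteEnergy},
\[
\limsup_{n\to\infty}\lVert(\gamma-1)(\delta g_n-g_n)\rVert_{\eps,0}\ll_\gamma1 .
\]
Now keep $\gamma$ fixed, take norms in (\ref{Eq:Split}) and multiply by $\eps^{1/2}$. Let first $n\to\infty$ and then $\eps\to0$. The second term disappears, and (\ref{Eq:Limit}) leaves us with
\begin{equation}\label{Eq:Final}
I(\gamma)\ll\lVert(\gamma_1)_\ast\tau-\tau\rVert_1 ,
\end{equation}
where the constant is independent of $\gamma$.

As $\varLambda_1$ is dense, there is a sequence of distinct elements $\gamma\in\varLambda$ along which $\gamma_1\to1$. The right-hand side of (\ref{Eq:Final}) then tends to zero. As $\varLambda$ is discrete, $\gamma_2$ leaves every compact subset of $G$. After passing to a subsequence there is $\xi_0\in\partial\bbh$ such that $\gamma_2^{-1}\xi\to\xi_0$ for all $\xi\in\partial\bbh$ but one. Then
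\[
I(\gamma)^2\to\int_{\partial\bbh}\bigl(u(\xi_0)-u(\xi)\bigr)^2\dd\xi>0 .
\]
This contradicts (\ref{Eq:Final}).
\end{proof}

\section{Monodromy groups}

\noindent
We now return to a torsion-free irreducible lattice $\varGamma\subset G\times G$ and the surface $S=\varGamma\backslash\bbh^2$. All curves are smooth and connected.

\subsection{The dichotomy}

\begin{Proposition}\label{Prop:Alternative}
Let $f\colon C\to S$ be non-constant, and let $\varLambda\subseteq\varGamma$ be a subgroup of infinite index containing $f_\ast\pi_1(C)$. Then $\varLambda_j$ is a lattice in $G$ for $j=1$ or $j=2$. There is a morphism $f'\colon\varLambda_j\backslash\bbh\to S$, covered by a modular embedding, such that every non-constant morphism from a curve to $S$ with monodromy group in $\varLambda$ factors through $f'$.
\end{Proposition}
\begin{proof}
By Lemma~\ref{Lem:MorphismGivesCurve} the group $\varLambda$ admits a curve. Its projections are injective and have algebraic entries, and it is not a lattice. By Theorem~\ref{Thm:Criterion} one projection, say $\varLambda_1$, is not dense. It is then discrete by Lemma~\ref{Lem:DiscreteOrDense}. Take $\psi$ from Proposition~\ref{Prop:Graph}, and let $f'$ be induced by $z\mapsto(z,\psi(z))$.
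\end{proof}

\begin{Theorem}\label{Thm:Dichotomy}
The monodromy group of a non-constant morphism $f\colon C\to S$ has infinite index in $\varGamma$ if and only if $f$ factors through a modular embedding.
\end{Theorem}
\begin{proof}
If the index is infinite, apply Proposition~\ref{Prop:Alternative} to $\varLambda=f_\ast\pi_1(C)$. Conversely, if $f$ factors through a modular embedding, then one projection of its monodromy group is discrete. This is impossible for a subgroup of finite index.
\end{proof}

\begin{Corollary}\label{Cor:Injective}
A non-constant morphism $f\colon C\to S$ is covered by a modular embedding if and only if $f_\ast$ is injective.
\end{Corollary}
\begin{proof}
If $\tif_j$ is a biholomorphism, then the $j$-th component of $f_\ast$ is conjugate to the inclusion $\pi_1(C)\subset G$, so $f_\ast$ is injective.

Conversely, let $f_\ast$ be injective with image $M$. Then $M$ has infinite abelianisation, so it has infinite index by Section~\ref{Subs:Lattices}. By Proposition~\ref{Prop:Alternative} some $M_j$ is a lattice, and $\tif_j$ induces a non-constant morphism $C\to C'=M_j\backslash\bbh$ that is an isomorphism on fundamental groups. So $C$ and $C'$ have the same Euler characteristic and hence the same area. Since
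\[
\operatorname{area}(C')\le\int_CJ_j\dd A\le\operatorname{area}(C),
\]
we get $J_j=1$. By the Schwarz--Pick lemma $\tif_j$ is a biholomorphism.
\end{proof}

\begin{Theorem}\label{Thm:Maximal}
Let $f\colon C\to S$ and $f^\ast\colon C^\ast\to S$ be non-constant, with monodromy groups $M$ and $M^\ast$.
\begin{enumerate}
\item If $M\subseteq\varLambda\subseteq\varGamma$ and $[\varGamma:\varLambda]$ is infinite, then $[\varLambda:M]$ is finite.
\item If $\langle M,M^\ast\rangle$ has infinite index in $\varGamma$, then $f(C)$ and $f^\ast(C^\ast)$ have the same Zariski closure.
\end{enumerate}
\end{Theorem}
\begin{proof}
In (i), some $\varLambda_j$ is a lattice by Proposition~\ref{Prop:Alternative}. So is its subgroup $M_j$, by Lemma~\ref{Lem:DiscreteOrDense}(ii), and $[\varLambda:M]=[\varLambda_j:M_j]$. In (ii), both morphisms factor through the same curve, by Proposition~\ref{Prop:Alternative} for $\varLambda=\langle M,M^\ast\rangle$.
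\end{proof}

Note that in (ii) the groups $M$ and $M^\ast$ may be replaced by arbitrary conjugates and by subgroups of arbitrarily large finite index. This amounts to changing the lifts and passing to unramified coverings of $C$ and $C^\ast$.

\subsection{Degrees and field automorphisms}

\begin{Corollary}\label{Cor:Numerical}
Let $f\colon C\to S$ be the normalisation of a closed irreducible algebraic curve in $S$. Its monodromy group has finite index in $\varGamma$ if and only if
\[
\int_C\tif_j^\ast\mathrm{d}A<2\pi\lvert\chi(C)\rvert\qquad\text{for }j=1\text{ and }j=2,
\]
where $\chi$ is the Euler characteristic.
\end{Corollary}
\begin{proof}
In a factorisation $f=f'\circ p$ through a smooth curve, $p$ is proper and birational, hence an isomorphism. So by Theorem~\ref{Thm:Dichotomy} the index is infinite if and only if some $\tif_j$ is a biholomorphism. This is the case of equality in the Schwarz--Pick lemma.
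\end{proof}

If $C$ is projective of genus $g$, the condition says that both summands of $\Omega^1_S=\mathcal{M}_1\oplus\mathcal{M}_2$ have degree less than $2g-2$ on $C$.

Now let $\varGamma$ be the image of a neat congruence subgroup of the group of norm one quaternions. For $\tau\in\Aut\bbc$ the variety $\tau S$ is then a surface of the same kind; see \cite[Section~5]{K}. Kucharczyk \cite[Theorem~B]{K} proved that if $f'\colon C'\to S$ is covered by a modular embedding, then so is $\tau f'\colon\tau C'\to\tau S$.

\begin{Corollary}\label{Cor:Galois}
In this situation, the monodromy group of a non-constant morphism $f\colon C\to S$ has finite index if and only if that of $\tau f\colon\tau C\to\tau S$ has finite index.
\end{Corollary}
\begin{proof}
By the result just quoted, applied to $\tau$ and $\tau^{-1}$, the morphism $f$ factors through a modular embedding if and only if $\tau f$ does. Now use Theorem~\ref{Thm:Dichotomy}.
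\end{proof}

\subsection{Application to triangle groups}

Take a compact triangle in $\bbh$ with angles $\alpha_1,\alpha_2,\alpha_3\in\pi\bbq$. The products of pairs of reflections in its sides are rotations $x_1,x_2,x_3$ about the vertices through the angles $2\alpha_i$, with $x_1x_2x_3=1$. Let $\varDelta$ be the group they generate, and put $t_i=\cos\alpha_i$. We recall some standard facts; see \cite{Tak} and \cite[Chapter~3]{MR}. The invariant trace field of $\varDelta$ is the totally real field
\[
F=\bbq(t_1^2,t_2^2,t_3^2,t_1t_2t_3).
\]
The group $\varDelta$ lies in $B^\times/F^\times$, where $B$ is its invariant quaternion algebra. All traces are algebraic integers, so a subgroup of finite index comes from the norm one units of an order of $B$. The algebra $B$ splits at a real place if and only if
\[
\mathfrak{d}=t_1^2+t_2^2+t_3^2+2t_1t_2t_3-1=\tfrac14(\tr[x_1,x_2]-2)
\]
is positive there. At each split place the $x_i$ become elliptic elements of $G$ without a common fixed point. If there are exactly two split places, they embed $\varDelta$ as a discrete subgroup of $G\times G$.

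\begin{Theorem}\label{Thm:Triangle}
Assume that $B$ splits at exactly two real places. Then either $\varDelta\subset G\times G$ has a discrete projection, or it is an irreducible lattice. In the second case it is cocompact if and only if $B$ is a division algebra.
\end{Theorem}
\begin{proof}
We construct a curve for $\varDelta$ by the method of \cite{CW}. Three elliptic elements with product one and no common fixed point are the products of pairs of reflections in the sides of the triangle spanned by their fixed points. So the two projections of $\varDelta$ come from triangles $T_1$ and $T_2$ with numbered vertices. Fix an ideal triangle $T_0$ with numbered vertices. After conjugating the projections by orientation-reversing isometries if necessary, all three numberings have the same orientation.

Let $\tif_j\colon T_0\to T_j$ be the conformal map respecting the vertices. The reflections in the sides of $T_0$ generate a free product of three groups of order two with fundamental domain $T_0$. Hence $\tif_j$ extends by Schwarz reflection to an equivariant holomorphic map $\bbh\to\bbh$. The orientation-preserving subgroup $\varPi$ is a torsion-free lattice, and it maps onto $\varDelta$ with its standard generators going to $x_1,x_2,x_3$. This is a curve for $\varDelta$.

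If neither projection is discrete, then both are dense by Lemma~\ref{Lem:DiscreteOrDense}, and $\varDelta$ is a lattice by Theorem~\ref{Thm:Criterion}. It is then commensurable with the group of norm one units of an order of $B$. This gives the remaining assertions.
\end{proof}

\begin{Example}\label{Ex:557}
Let $(\alpha_1,\alpha_2,\alpha_3)=(\frac\pi5,\frac{2\pi}5,\frac\pi7)$. Then $t_1^2+t_2^2=\frac34$ and $t_1t_2=\frac14$. So $F=\bbq(\sqrt5,\cos\frac\pi7)$ has degree six, and
\[
\mathfrak{d}=t_3^2+\tfrac12t_3-\tfrac14=(t_3-\cos\tfrac{2\pi}5)(t_3-\cos\tfrac{4\pi}5).
\]
The conjugates of $t_3$ are $\cos\frac\pi7$, $\cos\frac{3\pi}7$ and $\cos\frac{5\pi}7$, and only the first makes $\mathfrak{d}$ positive. Thus $B$ splits at two real places and ramifies at four. The second split place interchanges $t_1^2$ and $t_2^2$, so $T_2$ has angles $(\frac{2\pi}5,\frac\pi5,\frac\pi7)$.

The triangles $T_1$ and $T_2$ are congruent, so if one projection were discrete then both would be. Proposition~\ref{Prop:Graph}, applied in both directions to a torsion-free subgroup of finite index, would then give a biholomorphism $\psi$ of $\bbh$ with $\tif_2=\psi\circ\tif_1$. This isometry would take $T_1$ to $T_2$ respecting the numbering, which is absurd. Hence $\varDelta$ is a cocompact irreducible lattice in $G\times G$. It is generated by two elements of order five whose product has order seven.

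On a finite covering without orbifold points, the corresponding compact curve is immersed. The degree of its normal bundle is a positive multiple of
\[
\bigl(1-\tfrac15-\tfrac15-\tfrac17\bigr)-2\bigl(1-\tfrac15-\tfrac25-\tfrac17\bigr)=-\tfrac2{35}.
\]
So in this example the normal bundle is negative and there are no unipotent elements.
\end{Example}

\begin{Remark}
The proof gives no bound for the index of the monodromy group. It is also confined to two factors. For a curve in a quotient of $\bbh^k$ the measure $\mu$ still has the mean value property in each single factor, but Section~4 would require it in a product of $k-1$ factors. We do not know whether Theorem~A1 has an analogue for curves with Zariski dense monodromy on quaternionic Shimura varieties of dimension at least three.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{BL} W.~Ballmann and F.~Ledrappier, \emph{Discretization of positive harmonic functions on Riemannian manifolds and Martin boundary}, Actes de la Table Ronde de G\'eom\'etrie Diff\'erentielle (Luminy, 1992), S\'emin. Congr., vol.~1, Soc. Math. France, 1996, 77--92.

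\bibitem{BM} Y.~Benoist and S.~Miquel, \emph{Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. \textbf{169} (2020), 1485--1539.

\bibitem{Borel} A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972), 543--560.

\bibitem{BISG} R.~Boutonnet, A.~Ioana and A.~Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. \textbf{208} (2017), 715--802.

\bibitem{BFML} N.~Brody, D.~Fisher, M.~Mj and W.~van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem{CS} T.~Chinburg and M.~Stover, \emph{Geodesic curves on Shimura surfaces}, Topology Proc. \textbf{52} (2018), 113--121.

\bibitem{CW} P.~Cohen and J.~Wolfart, \emph{Modular embeddings for some non-arithmetic Fuchsian groups}, Acta Arith. \textbf{56} (1990), 93--110.

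\bibitem{FL} B.~Farb and E.~Looijenga, \emph{Arithmeticity of the monodromy of the Wiman--Edge pencil}, Ann. Inst. Fourier \textbf{71} (2021), 1325--1361.

\bibitem{Fur} H.~Furstenberg, \emph{Random walks and discrete subgroups of Lie groups}, Advances in Probability and Related Topics, vol.~1, Dekker, 1971, 1--63.

\bibitem{GS} P.~Griffiths and W.~Schmid, \emph{Recent developments in Hodge theory: a discussion of techniques and results}, Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press, 1975, 31--127.

\bibitem{Knapp} A.~W. Knapp, \emph{Doubly generated Fuchsian groups}, Michigan Math. J. \textbf{15} (1968), 289--304.

\bibitem{K} R.~A. Kucharczyk, \emph{Modular embeddings and automorphic Higgs bundles}, arXiv preprint, September 2015.

\bibitem{LS} T.~Lyons and D.~Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. \textbf{19} (1984), 299--323.

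\bibitem{MR} C.~Maclachlan and A.~W. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Graduate Texts in Mathematics, vol.~219, Springer, 2003.

\bibitem{Mar} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{McM} C.~T. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003), 857--885.

\bibitem{Moe} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006), 327--344.

\bibitem{MV} M.~M\"oller and E.~Viehweg, \emph{Kobayashi geodesics in $\mathcal{A}_g$}, J. Differential Geom. \textbf{86} (2010), 355--379.

\bibitem{NR} T.~Napier and M.~Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

\bibitem{Nori} M.~V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{16} (1983), 305--344.

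\bibitem{Num} E.~Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete \textbf{43} (1978), 309--318.

\bibitem{Roy} H.~L. Royden, \emph{The Picard theorem for Riemann surfaces}, Proc. Amer. Math. Soc. \textbf{90} (1984), 571--574.

\bibitem{Sarnak} P.~Sarnak, \emph{Notes on thin matrix groups}, Thin groups and superstrong approximation, Math. Sci. Res. Inst. Publ., vol.~61, Cambridge Univ. Press, 2014, 343--362.

\bibitem{SSW} P.~Schmutz Schaller and J.~Wolfart, \emph{Semi-arithmetic Fuchsian groups and modular embeddings}, J. London Math. Soc. (2) \textbf{61} (2000), 13--24.

\bibitem{Stover} M.~Stover, \emph{Geometry of the Wiman--Edge monodromy}, arXiv:2012.15708.

\bibitem{Tak} K.~Takeuchi, \emph{Arithmetic triangle groups}, J. Math. Soc. Japan \textbf{29} (1977), 91--106.

\bibitem{Vas} L.~N. Vaser\v{s}te\u{\i}n, \emph{The group $\SL_2$ over Dedekind rings of arithmetic type}, Mat. Sb. (N.S.) \textbf{89} (1972), 313--322.

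\end{thebibliography}

\end{document}
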